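# Lipschitz stable mappings are dense only in the nice dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pairs $(n,p)$ for which Lipschitz stable mappings are dense among the smooth mappings of a compact $n$-manifold into a $p$-manifold: they are exactly Mather's nice dimensions. This extends the theorem of du Plessis and Wall on $C^1$-stability. It disproves the conjecture that density persists on the boundary of the nice dimensions, and proves the conjecture that it fails beyond that boundary. The proof rescales unfoldings in regions analogous to the gradient canyons of functions of two variables. Inside a canyon, a bi-Lipschitz right-left equivalence has a limit which is rigid enough to preserve the $j$-invariant of each of Mather's first modular singularities.

## 1. Introduction

Let $M$ be a compact smooth manifold of dimension $n$ and let $N$ be a smooth manifold of dimension $p$, both without boundary. A mapping $F\in C^\infty(M,N)$ is *stable* if every nearby $G$ satisfies $G\circ\varphi=\psi\circ F$ for some diffeomorphisms $\varphi,\psi$. Mather [Ma1, Ma2] proved that stable mappings are dense precisely in an explicit range $n<\sigma(n,p)$, the *nice dimensions*. If $\varphi,\psi$ are only required to be homeomorphisms, density holds in all dimensions [Ma3]. If they are required to be $C^1$-diffeomorphisms, it again holds only in the nice dimensions, by du Plessis and Wall [dPW].

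The intermediate case of bi-Lipschitz homeomorphisms defines *Lipschitz stability*. Ruas and Trivedi [RT] showed that the modular strata which appear on the boundary $n=\sigma(n,p)$ are trivial for bi-Lipschitz contact equivalence. Ruas's survey [Ru, §6] presents the density problem as open and records two conjectures from her work with Nguyen and Trivedi: Lipschitz stable mappings should be dense when $n=\sigma(n,p)$, and not dense when $n>\sigma(n,p)$. Bi-Lipschitz moduli of function germs were discovered by Henry and Parusiński [HP]. For right-left equivalence they are studied in [NT] for functions, and in [Fe] for finite plane-to-plane germs. Those germs lie in the nice dimensions, so their moduli can be avoided by a perturbation.

Our method has parallels with the work of Migus, Păunescu and Tibăr [MPT2], which builds on [HP, PT, MPT1]. They study a function of two variables inside a *gradient canyon*, a thin horn around a polar arc where one edge of a Newton polygon dominates. They obtain invariants by comparing the values of the function along two polar arcs. Both steps have analogues for unfoldings. Since the target may now be distorted as well, the values themselves are no longer preserved, and we use the coincidences between them instead.

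**Main result.** For all $n$ and $p$,
$$
\text{Lipschitz stable mappings are dense in } C^\infty(M,N)\iff n<\sigma(n,p)\qquad\text{(Theorem 5.1).}
$$
Thus the first conjecture fails at every boundary pair, and the second is true. We assume no bound on the Lipschitz constants, and the equivalences need not be subanalytic or close to the identity.

**Local invariants.** Five types of singularities account for the failure of smooth density, and each carries a $j$-invariant. We prove that $j$ is a bi-Lipschitz invariant of any unfolding which is transverse to the rank stratum (Theorem 4.5). For functions of order at least three, the whole initial form is invariant up to linear equivalence (Proposition 4.1).

**Examples.** In Example 6.1, functions which are bi-Lipschitz right equivalent acquire a modulus once they are unfolded. Example 6.2 gives explicit families in the boundary dimensions $(8,6)$ and $(9,9)$.

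**Organisation of the paper.** Section 2 describes the five types. Section 3 constructs the limit of an equivalence inside a canyon, and Section 4 proves its rigidity. The density theorem is deduced in Section 5. The examples and a glossary come last.

## 2. Preliminaries

Two smooth mappings, or germs, are *bi-Lipschitz equivalent* if $G\circ\varphi=\psi\circ F$ with $\varphi,\psi$ locally bi-Lipschitz homeomorphisms. We write $A\asymp B$ when each side is bounded by a constant multiple of the other. Primes denote the data attached to $G$.

### 2.1. Regular unfoldings

In suitable coordinates, a germ $(\mathbb R^n,0)\to(\mathbb R^p,0)$ of rank $m$ has the form
$$
F(x,u)=(f(x,u),u),\qquad f(0,u)=0,\qquad \partial_xf(0,0)=0, \tag{1}
$$
where $x\in\mathbb R^a$, $u\in\mathbb R^m$ and $f$ takes values in $\mathbb R^b$. Set $k:=p-n=b-a$.

We call $F$ *regular* if $(x,u)\mapsto\partial_xf(x,u)$ is a submersion at $0$. This means that $j^1F$ is transverse to the rank stratum, so it does not depend on the coordinates.

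Let $Q$ be the initial form of $f(x,0)$, of degree $d\ge2$, and let $A(u)\in\operatorname{Hom}(\mathbb R^a,\mathbb R^b)$ be the linear part of $u\mapsto\partial_xf(0,u)$. If $d=2$, we write $Q(x,y)$ for the symmetric bilinear map with $Q(x,x)=Q(x)$, and $I$ for the span of the components of $Q$. Regularity then reads:

- for $d\ge3$, the map $u\mapsto A(u)$ is onto;
- for $d=2$, every linear map $\mathbb R^a\to\mathbb R^b$ has the form $A(u)+Q(y,\cdot)$.

### 2.2. The five types

We use the following open parts of Mather's modular strata.

**Type I** ($a=3$, $b\ge3$, $d=2$). The space $I$ is a net of conics without complex base points, whose Jacobian determinant defines a smooth cubic $E\subset\mathbb P^2$.

**Type II** ($a=4$, $b\ge8$, $d=2$). We have $\dim I=8$, and $E=\{[\ell]:\ell^2\in I\}$ is a smooth curve with real points. It is the transverse intersection of two quadrics in the dual space $\mathbb P^3$.

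**Type III** ($a=4$, $b=2$, $d=2$). Up to linear equivalence, $Q=(\sum x_i^2,\sum\lambda_ix_i^2)$ with $\lambda_1<\lambda_2<\lambda_3<\lambda_4$.

**Type IV** ($a\ge4$, $b=1$). The Hessian of $f(x,0)$ is positive semidefinite with three-dimensional kernel. On this kernel the cubic terms define a smooth cubic $E$.

**Type V** ($a=2$, $b=1$, $d=4$). The binary quartic $Q$ has four distinct complex roots.

In each case $j$ denotes the $j$-invariant of the curve $E$, or of the four points of $\mathbb P^1$.

Let $J$ be the space of polynomial maps $\mathbb R^a\to\mathbb R^b$ of degree at most $4$ without constant term. The jets of a given type form a submanifold $W\subset J$. For Types I–III it is locally defined by the vanishing of the linear terms and the value $\rho$ of $\dim I$, so its codimension is $ab+\bigl(\binom{a+1}{2}-\rho\bigr)(b-\rho)$. For Type IV the codimension is $a+6$, and for Type V it is $2+3+4$. We obtain:

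| $k=p-n$ | type | $\operatorname{codim}W=\sigma(n,p)$ |
|---|---|---|
| $k\ge4$ | II | $6k+8$ |
| $0\le k\le3$ | I | $6k+9$ |
| $k=-1$ | V | $9$ |
| $k=-2$ | III | $8$ |
| $k\le-3$ | IV | $7-k$ |

The function $j$ is a non-constant rational function of the net, pencil or form involved (for nets, see Example 6.2). Hence it is analytic and nowhere locally constant on $W$.

**Theorem 2.1** (Mather [Ma1, Ma2]). *With $\sigma$ as in the table, stable mappings are dense in $C^\infty(M,N)$ if and only if $n<\sigma(n,p)$.*

We shall need some classical facts about nets.

**Lemma 2.2.** *Let $Q:\mathbb R^3\to\mathbb R^3$ be of Type I.*

(a) *For $[\delta]\in E$ the map $Q(\delta,\cdot)$ has rank two. If $\delta^*$ spans its kernel, then $[\delta^*]\in E$ and $[\delta^*]\neq[\delta]$.*

(b) *If $y_1,y_2$ are nonzero critical points and $Q(y_1)=Q(y_2)$, then $y_2=\pm y_1$.*

(c) *For all but finitely many $[\delta]\in E$, the vector $Q(\delta^*)$ is not in the image of $Q(\delta,\cdot)$.*

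(d) *The products $\delta\delta^*$ span the kernel of $Q:S^2\mathbb C^3\to\mathbb C^3$.*

*Proof.* (a) A smaller rank would give a singular point of $E$. The rest follows from the symmetry of $Q(\cdot,\cdot)$ and the absence of base points.

(b) We have $Q(y_1-y_2,\,y_1+y_2)=0$. If $y_2\neq\pm y_1$, then $y_1,y_2$ are independent, since there is no base point. Then $y_1$, $y_2$, $y_1\pm y_2$ give four collinear points of $E$, which is impossible.

(c) Let $\tau$ annihilate the image of $Q(\delta,\cdot)$. The differential of the Jacobian determinant at $\delta$ is proportional to $\tau Q(\delta^*,\cdot)$. So if $\tau Q(\delta^*)=0$, then $\delta^*$ is tangent to the cone over $E$, and the map $E\to\mathbb P^2$ given by $Q$ has zero derivative at $[\delta]$. This map is non-constant, because $Q$ has no base point.

(d) The kernel has dimension three, and every fibre of $[\delta]\mapsto[\delta\delta^*]$ has exactly two points. If the image were a line, $E$ would be an unramified double cover of $\mathbb P^1$. ∎

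### 2.3. Tangent maps

If $\varphi$ is a bi-Lipschitz germ, the maps $r^{-1}\varphi(r\,\cdot)$ and their inverses converge locally uniformly along some sequence $r\to0$. The limit $\Theta$ is a bi-Lipschitz homeomorphism of $\mathbb R^n$, called a *tangent map*. This device, and arguments like the next one, appear in [Sa, NRT].

**Lemma 2.3.** *Let $F,G:(\mathbb R^n,0)\to(\mathbb R^p,0)$ be smooth, and suppose that $|G\circ\varphi|\asymp|F|$ with $\varphi$ bi-Lipschitz.*

(a) *A tangent map $\Theta$ sends $\ker dF$ onto $\ker dG$. In particular the ranks agree.*

(b) *Suppose this rank is $p-1$, and let $\tau,\tau'$ be nonzero covectors annihilating the images of $dF$, $dG$. Then the quadratic forms $\tau\,d^2F|_{\ker dF}$ and $\tau'd^2G|_{\ker dG}$ have the same rank.*

*Proof.* Passing to the limit gives $|dG(\Theta\xi)|\asymp|dF(\xi)|$, which proves (a).

Let $\xi\in\ker dF$ be a zero of the first form. Then $F(r\xi+r^2\eta)=o(r^2)$ for a suitable $\eta$. Hence $G=o(r^2)$ at points $r\Theta\xi+o(r)$, and applying $\tau'$ shows that $\Theta\xi$ is a zero of the second form. By symmetry, $\Theta$ matches the two null cones. For a form of signature $(i_+,i_-)$, the complement of the null cone has the homotopy type of $S^{i_+-1}\sqcup S^{i_--1}$, where $S^{-1}=\emptyset$. This determines $i_++i_-$. ∎

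## 3. The canyon of an unfolding

Mark each monomial of $f$ by its degrees in $x$ and in $u$. The resulting Newton polygon is supported by the segment joining $(d,0)$ to $(1,1)$. The terms on this edge dominate in the region
$$
|x|\lesssim r,\qquad |u|\lesssim r^{d-1},
$$
where $|\partial_xf|\lesssim r^{d-1}$. This region plays the role of the gradient canyon.

**Definition 3.1.** The *edge model* of $F$ is the family of polynomial maps
$$
q_u(x):=Q(x)+A(u)x .
$$
An *equivalence of edge models* is a bi-Lipschitz homeomorphism of $\mathbb R^a\times\mathbb R^m$ which fixes $0$, has the form $(x,u)\mapsto(X(x,u),U(u))$, and satisfies, uniformly in $x_1,x_2,u$,
$$
\bigl|q'_{U(u)}(X(x_1,u))-q'_{U(u)}(X(x_2,u))\bigr|\asymp|q_u(x_1)-q_u(x_2)|. \tag{2}
$$

Lemma 2.3 then applies to $q_u$ and $q'_{U(u)}$ at any pair of corresponding points.

**Lemma 3.2.** *Let $F=(f,u)$ and $G=(g,u)$ be bi-Lipschitz equivalent germs of the form (1), with the same $d$. Then their edge models are equivalent. If $d\ge3$, the map $X$ may be taken independent of $u$.*

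*Proof.* Write $\varphi=(\varphi_1,\varphi_2)$ and $\psi=(\psi_1,\psi_2)$, and let $L$ be a Lipschitz constant for these maps and their inverses. Put $D_r(x,u)=(rx,r^{d-1}u)$. All estimates below are uniform on compact sets. By Taylor's formula,
$$
r^{-d}f(D_r(x,u))=q_u(x)+O(r), \tag{3}
$$
and similarly for $g$. Define
$$
X_r(x,u)=r^{-1}\varphi_1(rx,r^{d-1}u),\qquad U_r(u)=r^{1-d}\psi_2(0,r^{d-1}u).
$$
Both maps are $L$-Lipschitz and vanish at $0$, and $X_r$ is $Lr^{d-2}$-Lipschitz in $u$.

The identity $G\circ\varphi=\psi\circ F$ gives $\varphi_2(x,u)=\psi_2(f(x,u),u)$. Since $f\circ D_r=O(r^d)$, it follows that
$$
D_r^{-1}\circ\varphi\circ D_r=(X_r,\ U_r+O(r)).
$$
The same holds for $\varphi^{-1}$. Along a sequence $r\to0$ we therefore obtain mutually inverse Lipschitz limits of the required form.

Finally,
$$
|g(\varphi(x_1,u))-g(\varphi(x_2,u))|\le L\,|f(x_1,u)-f(x_2,u)|.
$$
Rescaling and using (3) gives one inequality of (2). The inverse gives the other. ∎

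By the splitting lemma with parameters, a regular germ of Type IV can be written as
$$
F(x,z,u)=(|z|^2+f(x,u),\,u),\qquad x\in\mathbb R^3,
$$
where $(f,u)$ is regular, $d=3$, and $Q$ defines $E$. By the edge model of such a germ we mean that of $(f,u)$.

**Lemma 3.3.** *The conclusion of Lemma 3.2, with $X$ independent of $u$, holds for regular germs of Type IV.*

*Proof.* Let $Z$ be the $z$-component of $\varphi$, and let $x=O(r)$, $u=O(r^2)$. Then $\partial_xf(x,u)=O(r^2)$. By regularity there is $\tilde u=u+O(r^2)$ such that $(x,0,\tilde u)$ is a critical point of $F$. Its image under $\varphi$ is critical for $G$ by Lemma 2.3, so $Z(x,0,\tilde u)=0$. Hence
$$
Z(x,0,u)=O(r^2).
$$

Now repeat the proof of Lemma 3.2 for the $x$- and $u$-components of $\varphi$ and $\varphi^{-1}$, restricted to $z=0$. The extra term $|Z|^2=O(r^4)$ is negligible against $r^3$.

The two limits are still mutually inverse. Indeed, replacing $Z$ by $0$ changes the $x$-component of $\varphi^{-1}$ by $O(r^2)$. It changes the $u$-component by $O(r^4)$, since that component factors through $G$. ∎

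### 3.1. Comparing two polar arcs

When $d=2$, the map $X$ may depend on $u$, and a second rescaling is needed. The critical points of $Q$ come in pairs of rays $\pm s\delta$, $s>0$, along which $Q$ takes the same values. The parameter $u$ separates these values, and we shall measure by how much. This is the analogue of the second-level comparison of [MPT1, MPT2].

Let $\tau Q(\delta,\cdot)=0$, with $\delta$ and $\tau$ nonzero, and put
$$
\ell_\delta(u):=\tau A(u)\delta .
$$
The functional $\tau\otimes\delta$ annihilates all the maps $Q(y,\cdot)$. By regularity, composition with $A$ is injective on such functionals, so $\ell_\delta\ne0$. In the next lemma $\tau$ is determined by $\delta$ up to a factor.

**Lemma 3.4.** *Let $(X,U)$ be an equivalence of regular edge models, both of Type I with $b=3$, or both of Type III. Let $\delta\neq0$ be a real critical point of $Q$ such that $\tau Q$ does not vanish identically on $\ker Q(\delta,\cdot)$. Then there are a critical point $\delta'\ne0$ of $Q'$ and $c\ne0$ such that*
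$$
\ell'_{\delta'}\circ U=c\,\ell_\delta .
$$

*Proof.* In both types the differential has rank $b-1$ at each nonzero critical point, and two such points with the same value are equal or opposite. For Type I this is Lemma 2.2. For Type III the critical set is the union of the coordinate axes.

Choose $e$ with $Q(\delta,e)=0$ and normalise $\tau$ so that $\tau Q(e)=1$. For $h\ge0$ and $s\to\infty$ set
$$
x_s(h)=s\delta+\sqrt{sh}\,e .
$$
The points $X(\pm s\delta,0)$ are distinct critical points of $Q'$ with the same value. So they are $\pm y_s$, where $|y_s|\asymp s$. Choose unit covectors $\tau_s$ with $\tau_sQ'(y_s,\cdot)=0$. Along a sequence $s\to\infty$ we may assume that $y_s/s\to\delta'$, that $\tau_s\to\tau'$, and, by Arzelà–Ascoli, that
$$
X(\pm x_s(h),0)=\pm\bigl(y_s+\sqrt s\,\Xi_\pm(h)\bigr)+o(\sqrt s),
$$
with $\Xi_\pm$ continuous and $\Xi_\pm(0)=0$.

For fixed $\eta$ and $u$, the point $X(\pm x_s(h)+\eta,u)$ has the same expansion, because $X$ is Lipschitz. Put $\theta_\pm(h)=\tau'Q'(\Xi_\pm(h))$. Since $\tau_sQ'(y_s,\cdot)=0$, we get
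$$
\tau_s\,q'_{U(u)}\bigl(X(\pm x_s(h)+\eta,u)\bigr)=s\bigl[\theta_\pm(h)\pm\ell'_{\delta'}(U(u))\bigr]+o(s). \tag{4}
$$
On the other hand,
$$
q_u(x_s(h_1)+\eta)-q_u(-x_s(h_2))=s\bigl[(h_1-h_2)Q(e)+2A(u)\delta+2Q(\delta,\eta)\bigr]+O(\sqrt s).
$$
The image of $Q(\delta,\cdot)$ is $\ker\tau$. So if $h_2-h_1=2\ell_\delta(u)$, we can choose $\eta$ to make the last bracket vanish. Then (2) and (4) give
$$
h_2-h_1=2\ell_\delta(u)\quad\Longrightarrow\quad\theta_-(h_2)-\theta_+(h_1)=2\ell'_{\delta'}(U(u)). \tag{5}
$$

Taking $u=0$ shows that $\theta_+=\theta_-=:\theta$. Since $\ell_\delta$ takes all real values, $\theta(h_2)-\theta(h_1)$ depends only on $h_2-h_1$. As $\theta$ is continuous and $\theta(0)=0$, we have $\theta(h)=ch$. Now (5) gives $\ell'_{\delta'}\circ U=c\,\ell_\delta$. Finally $c\ne0$, because $U$ is onto and $\ell'_{\delta'}\neq0$. ∎

## 4. Bi-Lipschitz rigidity of the initial form

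Throughout this section $(X,U)$ is an equivalence of regular edge models. We show that it preserves certain families of linear subspaces, and that these determine $j$. The use of preserved families of curves to force rigidity is familiar from the topological theory of diagrams of mappings [Du, Na].

**Proposition 4.1.** *Let $a\ge2$, $b=1$ and $d\ge3$, and let $X$ be independent of $u$. Then $X$ is linear, and $Q'\circ X=cQ$ for some $c\neq0$.*

*Proof.* For $x_1\ne x_2$ put
$$
H(x_1,x_2)=\{u:\ A(u)(x_1-x_2)=Q(x_2)-Q(x_1)\}.
$$
By regularity this is an affine hyperplane of $\mathbb R^m$, and $H(x_1,x_2)$ is parallel to $H(x_3,x_4)$ if and only if $x_1-x_2$ is parallel to $x_3-x_4$.

By (2), the bijection $U$ maps $H(x_1,x_2)$ onto $H'(X(x_1),X(x_2))$. Two hyperplanes are parallel exactly when they are equal or disjoint, so $U$ preserves parallelism among them. Hence $X$ and $X^{-1}$ preserve collinearity. By the fundamental theorem of affine geometry, $X$ is linear.

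For $u=0$, (2) shows that $Q'\circ X$ is constant on each level set of $Q$. By homogeneity, $Q'\circ X=cQ$ on an open cone, and therefore everywhere. ∎

**Proposition 4.2.** *If both models are of Type I, then $j=j'$.*

*Proof.* **Step 1: reduction to $b=3$.** After a linear change of the target, $Q=(Q_0,0)$ and $A=(A_0,B)$, where $Q_0$ and $A_0$ take values in $\mathbb R^3$. The map $q_u$ fails to be immersive at $y$ exactly when some $\delta\ne0$ satisfies
$$
2Q_0(y,\delta)+A_0(u)\delta=0,\qquad B(u)\delta=0 .
$$
If $B(u)=0$, these points $y$ form the zero set of a real polynomial of degree three, which has dimension two.

If $B(u)\ne0$, then $[\delta]$ is confined to a line of $\mathbb P^2$. Each $[\delta]\notin E$ gives one point $y$, and each of the at most three points of $E$ gives at most a line. So the dimension is at most one.

By Lemma 2.3, $U$ maps $\ker B$ onto $\ker B'$. Restricting to these subspaces gives an equivalence of regular models with $b=3$.

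**Step 2: the case $b=3$.** The map $[\delta]\mapsto[\ell_\delta]$ embeds the complex curve $E$ in the projective space of linear forms in $u$. Indeed, $[\delta]\mapsto[\tau\otimes\delta]$ is an embedding, and composition with $A$ is injective on its span.

The real cubic $E$ has infinitely many real points. By Lemma 2.2(c), Lemma 3.4 applies to all but finitely many of them. Let $\mathcal L$ be the span of the corresponding forms $\ell_\delta$. Then $\ell\mapsto\ell\circ U^{-1}$ is an injective linear map from $\mathcal L$ to the space of linear forms. It sends infinitely many points of the embedded curve $E$ into the embedded curve $E'$. By Zariski density it embeds $E$ into $E'$, so these curves are isomorphic. ∎

**Proposition 4.3.** *Let $Q$ be of Type II, and suppose that $Q'(y,\delta)\ne0$ for all nonzero real $y,\delta$. Then $\dim I'=8$. If $Q'$ is also of Type II, then $j=j'$.*

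*Proof.* Write $V=\mathbb R^4$. The kernel of $Q:S^2V\to\mathbb R^b$ is the pencil of quadrics defining $E$. Since $E$ is smooth, its nonzero members have rank at least three. So $Q(y,\delta)\neq0$ for nonzero $y,\delta$ as well. For $\delta\ne0$ set
$$
\Lambda_\delta=\{u:\ A(u)\delta\in Q(V,\delta)\}.
$$

**Step 1: $U$ preserves these subspaces.** Let $\Theta$ be a limit of $s^{-1}X(s\,\cdot,0)$ along a sequence $s\to\infty$. It is a homeomorphism of $V$ fixing $0$.

If $u\in\Lambda_\delta$, choose $y$ with $2Q(y,\delta)+A(u)\delta=0$. Then $q_u(y+s\delta)=q_u(y-s\delta)$ for all $s$. Write $X(y\pm s\delta,u)=y_s\pm\delta_s$. By (2),
$$
2Q'(y_s,\delta_s)+A'(U(u))\delta_s=0 .
$$
Since $|Q'(y_s,\delta_s)|\asymp|y_s||\delta_s|$ and $\delta_s\ne0$, the points $y_s$ are bounded. Hence $\delta_s/s\to\Theta\delta$, and $U(u)\in\Lambda'_{\Theta\delta}$. The same argument for the inverse gives
$$
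U(\Lambda_\delta)=\Lambda'_{\Theta\delta}.
$$
In particular, the dimensions of all finite intersections of these subspaces are preserved.

**Step 2: computing the dimensions.** By regularity, the codimension of $\Lambda_{\delta_1}\cap\dots\cap\Lambda_{\delta_\nu}$ is the rank of the evaluation map
$$
\operatorname{Hom}(V,\mathbb R^b)\longrightarrow\bigoplus_{i=1}^{\nu}\mathbb R^b/Q(V,\delta_i).
$$
The target has dimension $\nu k$. If the $\delta_i$ are independent, the map is onto.

Suppose instead that they span a subspace $\Pi$ of dimension $\nu-1$, and that any $\nu-1$ of them are independent. After rescaling, $\sum\delta_i=0$. Summation then identifies the cokernel with $\mathbb R^b/Q(V,\Pi)$, where $Q(V,\Pi)$ denotes the linear span of the values. So the codimension is
$$
\nu k-b+\dim Q(V,\Pi). \tag{6}
$$
The same formulas hold for $Q'$.

**Step 3: recovering the curve.** If $\dim\Pi\le2$, then $\dim Q(V,\Pi)\le7<b$, and likewise for $Q'$. Thus linear dependence of two or three vectors is detected by the codimension. So $\Theta$ induces a collineation of $\mathbb P^3(\mathbb R)$, which is a projective transformation.

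For $\nu=4$, formula (6) shows that this transformation preserves the function $\Pi\mapsto\dim Q(V,\Pi)$ on hyperplanes. If $\Pi=\ker\ell$, then
$$
\dim Q(V,\Pi)=\dim I-\dim(I\cap\mathbb R\ell^2).
$$
For $Q$ this function equals $7$ on $E(\mathbb R)$ and $8$ elsewhere. It therefore takes both values for $Q'$, which forces $\dim I'=8$. Moreover $E(\mathbb R)$ and $E'(\mathbb R)$ are projectively equivalent. They are Zariski dense in $E$ and $E'$, so $j=j'$. ∎

**Proposition 4.4.** *If both models are of Type III, then $j=j'$.*

*Proof.* Translate $x$ by a linear function of $u$, discard the terms independent of $x$, and make a linear change of $u$. By regularity we may assume that
$$
q_u(x)=\Bigl(\sum_{i=1}^4x_i^2,\ \sum_{i=1}^4\lambda_ix_i^2+2u_ix_i\Bigr),
$$
and similarly for $q'$. The coordinates $u_5,\dots,u_m$, if any, do not occur.

Lemma 3.4 applies to each coordinate vector $\delta=e_i$, with $\tau=(-\lambda_i,1)$ and $\ell_\delta=2u_i$. Thus
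$$
U_{\pi(i)}(u)=c_iu_i\qquad(i=1,\dots,4) \tag{7}
$$
for some permutation $\pi$ and nonzero constants $c_i$.

Let $\Delta$ be the set of $u$ for which $q_u$ has a point $x$ of rank one where the quadratic form of Lemma 2.3(b) has rank one. Then $U(\Delta)=\Delta'$. We compute $\Delta$.

The Hessian of $\tau q_u$ has rank at least three, and restriction to a hyperplane lowers the rank by at most two. So at such a point $\tau$ is proportional to $(-\lambda_\nu,1)$ for some $\nu$. The condition $\tau\,dq_u(x)=0$ reads
$$
u_\nu=0,\qquad x_i=\frac{u_i}{\lambda_\nu-\lambda_i}\quad(i\ne\nu).
$$
The rank of $dq_u(x)$ is one exactly when $x\neq0$, and its kernel is then $x^\perp$. The form $\sum(\lambda_i-\lambda_\nu)\xi_i^2$ has rank one on $x^\perp$ if and only if
$$
x_\nu=0\qquad\text{and}\qquad\sum_{i\ne\nu}\frac{x_i^2}{\lambda_i-\lambda_\nu}=0 .
$$
This is impossible for $\nu=1,4$. Hence $\Delta=\Delta_2\cup\Delta_3$, where
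$$
\Delta_\nu=\Bigl\{u:\ u_\nu=0,\ \ \sum_{i\ne\nu}\frac{u_i^2}{(\lambda_i-\lambda_\nu)^3}=0,\ \ (u_1,\dots,u_4)\ne0\Bigr\}.
$$

At a generic point of $\Delta_\nu$, only $u_\nu$ vanishes among $u_1,\dots,u_4$. So $\pi$ preserves $\{2,3\}$ and $\{1,4\}$. On $\{u_2=u_3=0\}$, the set $\Delta_\nu$ is given by
$$
u_1^2/u_4^2=\kappa_\nu^3,\qquad \kappa_\nu=\frac{\lambda_\nu-\lambda_1}{\lambda_4-\lambda_\nu}.
$$
By (7), the ratio $\kappa_2/\kappa_3$ is preserved up to inversion. It is a cross-ratio of $\lambda_1,\dots,\lambda_4$, so $j=j'$. ∎

We can now state the local result. Its second part says that the type is recognised among nearby jets.

**Theorem 4.5.** *Fix one of the five types, together with $a$, $b$ and $m$.*

(a) *Bi-Lipschitz equivalent regular germs of this type have the same $j$-invariant.*

(b) *Every $z_0\in W$ has a neighbourhood $O\subset J$ with the following property. Let $G=(g(x,u),u)$, where $\partial_xg$ is a submersion at $0$ and the 4-jet of $g(\cdot,0)$ lies in $O$. If $G$ is bi-Lipschitz equivalent to a regular germ $F$ of this type, then that jet lies in $W$.*

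*Proof.* Part (a) follows from Lemmas 3.2 and 3.3 and Propositions 4.1–4.4.

In (b), Lemma 2.3(a) gives $\partial_xg(0)=0$. The remaining conditions defining $W$ are open, apart from one rank or order condition, which we check in each case.

**Type I.** After a linear change of the target, the first three components $Q_0'$ of $Q'$ form a net of Type I, with cubic $E'$. By Lemmas 3.2 and 2.3, the set where $Q'$ is not immersive has dimension two, as it has for $Q$. So $Q'(\delta,\delta^*)=0$ for infinitely many $[\delta]\in E'$, and hence for all of them. By Lemma 2.2(d), $Q'$ vanishes on the kernel of $Q_0':S^2\mathbb C^3\to\mathbb C^3$. Therefore $\dim I'=3$.

**Type II.** The hypothesis on $Q'$ in Proposition 4.3 holds near $z_0$. So $\dim I'=8$.

**Type III.** There is no further condition.

**Type IV.** The Hessian has corank three, by Lemma 2.3(b).

**Type V.** We have $G(\varphi(x,0))=\psi(F(x,0))=O(|x|^4)$. Hence $\varphi_2(x,0)=O(|x|^4)$ and $g(\varphi_1(x,0),0)=O(|x|^4)$. A tangent map of $\varphi$ sends the $x$-plane onto itself, by Lemma 2.3(a). So $g(\cdot,0)$ cannot have an initial form of degree less than four. ∎

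## 5. Density of Lipschitz stable mappings

**Theorem 5.1.** *Lipschitz stable mappings are dense in $C^\infty(M,N)$ if and only if $n<\sigma(n,p)$.*

*More precisely, if $n\ge\sigma(n,p)$, there is a nonempty open set $\mathcal U\subset C^\infty(M,N)$ such that every neighbourhood of every $F\in\mathcal U$ meets uncountably many bi-Lipschitz equivalence classes.*

*Proof.* Stable mappings are Lipschitz stable, so density for $n<\sigma$ follows from Theorem 2.1.

Suppose that $n\ge\sigma$, and take the type given by the table. Choose $z_0\in W$ with $dj(z_0)\ne0$. Let $O$ be an open neighbourhood of $z_0$ as in Theorem 4.5(b), so small that $W\cap O$ is closed in $O$ and $dj\neq0$ on it.

**Step 1: a countable invariant.** For $G\in C^\infty(M,N)$, let $S(G)$ be the set of points where the germ of $G$ is bi-Lipschitz equivalent to a regular germ of our type. By Theorem 4.5(a), the $j$-invariant defines a function $j_G:S(G)\to\mathbb R$.

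Let $\mathcal J(G)$ be the set of values of $j_G$ at its local maxima. It depends only on the bi-Lipschitz equivalence class of $G$. It is countable, because each of its elements is the maximum of $j_G$ on some member of a fixed countable basis of $M$.

**Step 2: a local model.** The derivatives $\partial z_0/\partial x_1,\dots,\partial z_0/\partial x_a$ are independent in $J/T_{z_0}W$. Indeed, suppose that $\partial_\xi z_0$ is tangent to $W$.

- In Types I–III this gives $Q(\xi,\cdot)=0$.
- In Type IV, $\xi$ lies in the kernel of the Hessian, and the cubic on that kernel has zero derivative along $\xi$.
- In Type V, the quartic has zero derivative along $\xi$.

In every case $\xi=0$.

Complete these derivatives to a basis of $J/T_{z_0}W$ by $\phi_1,\dots,\phi_{\sigma-a}\in J$. Choose a smooth curve $z_t$ in $W$ through $z_0$ with $j(z_t)=j(z_0)+t$. For $u=(v,w)\in\mathbb R^{\sigma-a}\times\mathbb R^{n-\sigma}$ put
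$$
f^0(x,v,w)=z_{-|w|^2}(x)+\sum_iv_i\phi_i(x).
$$
Denote by $j^4_xf:\mathbb R^n\to J$ the partial 4-jet of a map $f$ in the variables $x$, without its constant term. On a sufficiently small closed ball $\mathbb B$ around $0$, the map $f=f^0$ has these properties:

1. $j^4_xf$ takes values in $O$ and is transverse to $W$;
2. $\partial_xf$ is a submersion;
3. the set $\mathbb B\cap(j^4_xf)^{-1}(W)$ is nonempty, and $j\circ j^4_xf$ attains its maximum on this set only in the interior of $\mathbb B$.

Here (2) follows from transversality at $0$, since $W$ lies in the subspace of jets without linear terms. For (3), the set is $\mathbb B\cap\{x=v=0\}$, and the function on it is $j(z_0)-|w|^2$.

**Step 3: the open set.** Choose $F^0\in C^\infty(M,N)$ which equals $(f^0,u)$ near $\mathbb B$ in suitable charts. If $F$ is close to $F^0$, we may take its last $m$ components as the source coordinates $u$. Then $F=(f(x,u),u)$ near $\mathbb B$, with $f$ depending continuously on $F$.

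Properties (1)–(3) persist for $F$ in an open neighbourhood $\mathcal U$ of $F^0$. The maximum $\mu(F)$ in (3) is continuous on $\mathcal U$: it is upper semicontinuous by compactness, and lower semicontinuous by transversality.

By Theorem 4.5(b), the set $S(F)$ coincides with $(j^4_xf)^{-1}(W)$ in the interior of $\mathbb B$, and $j_F=j\circ j^4_xf$ there. Consequently
$$
\mu(F)\in\mathcal J(F)\qquad\text{for all }F\in\mathcal U. \tag{8}
$$

**Step 4: moving the invariant.** Fix $F\in\mathcal U$, and a point $(x^*,u^*)$ where the maximum is attained. Let $\zeta_t$ be a curve in $W$, starting at $j^4_xf(x^*,u^*)$, along which $j$ increases strictly. Let $\chi$ be a cut-off function supported in the interior of $\mathbb B$ and equal to $1$ near $(x^*,u^*)$. Replace $f$ by
$$
f(x,u)+\chi(x,u)\,(\zeta_t-\zeta_0)(x-x^*).
$$
This gives a path $F_t$ in $\mathcal U$ with $F_0=F$, and with $\mu(F_t)>\mu(F)$ for small $t>0$.

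By continuity, $\mu$ takes a whole interval of values on every neighbourhood of $F$. By (8) and Step 1, it takes only countably many values on each equivalence class. The theorem follows. ∎

**Corollary 5.2.** *Consider any notion of equivalence which is implied by smooth right-left equivalence and implies bi-Lipschitz equivalence. The mappings stable for this notion are dense if and only if $n<\sigma(n,p)$.*

For $C^1$-equivalence this recovers the density theorem of [dPW].

## 6. Examples

**Example 6.1.** For $\lambda>-2$, $\lambda\neq2$, consider
$$
Q_\lambda(x,y)=x^4+\lambda x^2y^2+y^4 .
$$
These forms are positive definite. The radial map $\xi\mapsto(Q_\lambda(\xi)/Q_{\lambda'}(\xi))^{1/4}\xi$ is a bi-Lipschitz right equivalence between any two of them. So their constant unfoldings are equivalent, and regularity cannot be dropped from Theorem 4.5.

The unfoldings
$$
(x,y,u_1,u_2)\longmapsto(Q_\lambda(x,y)+u_1x+u_2y,\ u_1,\ u_2)
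$$
are regular of Type V. Their bi-Lipschitz class therefore determines
$$
j=\frac{16(\lambda^2+12)^3}{(\lambda^2-4)^2}.
$$
Adding five parameters, as coefficients of $x^2,xy,y^2,x^2y,xy^2$, gives germs $(\mathbb R^9,0)\to(\mathbb R^8,0)$ transverse to $W$. For these the singularity cannot be removed by a perturbation.

**Example 6.2.** In dimensions $(8,6)$, the germ $(q_u(x),u)$ from the proof of Proposition 4.4, with $u\in\mathbb R^4$, has the bi-Lipschitz invariant
$$
\frac{(\lambda_2-\lambda_1)(\lambda_4-\lambda_3)}{(\lambda_4-\lambda_2)(\lambda_3-\lambda_1)}\in(0,1).
$$

In dimensions $(9,9)$, let $A(u)$ be the general $3\times3$ matrix with zero diagonal, and put
$$
Q_\lambda=(x_1^2+2\lambda x_2x_3,\ x_2^2+2\lambda x_1x_3,\ x_3^2+2\lambda x_1x_2),\qquad F_\lambda=(Q_\lambda(x)+A(u)x,\ u).
$$
For all but finitely many $\lambda$ this germ is regular of Type I, and $E$ is the cubic
$$
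\lambda^2(x_1^3+x_2^3+x_3^3)=(1+2\lambda^3)\,x_1x_2x_3 .
$$
Its $j$-invariant is a non-constant rational function of $\lambda$. So each bi-Lipschitz right-left class contains only finitely many of the $F_\lambda$. On the other hand, $|F_\lambda|\asymp|x|^2+|u|$ for all these $\lambda$, in agreement with the contact triviality of [RT].

## Glossary of notation

- $a,b,m,k$: dimensions of kernel and cokernel, rank, and $p-n$ (Section 2.1).
- $Q,d,A,I$: initial form, its degree, the linear terms of the unfolding, and the span of the components of $Q$ (Section 2.1).
- $J,W,\sigma,E,j$: jet space, modular stratum, its codimension, the associated curve, and the $j$-invariant (Section 2.2).
- $q_u$, $(X,U)$: edge model and equivalence of edge models (Definition 3.1).
- $\ell_\delta$: the linear form separating the critical values along $\pm s\delta$ (Section 3.1).
- $\mathcal J(G)$: the set of local maximum values of $j_G$ (Section 5).

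## References

[dPW] A. A. du Plessis, C. T. C. Wall, *On $C^1$-stability and $\mathcal A^{(1)}$-determinacy*, Publ. Math. IHÉS 70 (1989), 5–46.

[Du] J.-P. Dufour, *Familles de courbes planes différentiables*, Topology 22 (1983), 449–474.

[Fe] A. Fernandes, *Bi-Lipschitz right-left equivalence of finite plane-to-plane germs*, arXiv:2611.19673.

[HP] J.-P. Henry, A. Parusiński, *Existence of moduli for bi-Lipschitz equivalence of analytic functions*, Compositio Math. 136 (2003), 217–235.

[Ma1] J. N. Mather, *Stability of $C^\infty$ mappings V: Transversality*, Adv. Math. 4 (1970), 301–336.

[Ma2] J. N. Mather, *Stability of $C^\infty$ mappings VI: The nice dimensions*, Lecture Notes in Math. 192, Springer, 1971, 207–253.

[Ma3] J. N. Mather, *Stratifications and mappings*, in: Dynamical Systems, Academic Press, 1973, 195–232.

[MPT1] P. Migus, L. Păunescu, M. Tibăr, *On higher Lipschitz invariants*, arXiv:2504.13671.

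[MPT2] P. Migus, L. Păunescu, M. Tibăr, *Bi-Lipschitz invariance of Newton polygons along gradient canyons*, arXiv:2601.12897.

[Na] I. Nakai, *On topological types of polynomial mappings*, Topology 23 (1984), 45–66.

[NRT] N. Nguyen, M. A. S. Ruas, S. Trivedi, *Classification of Lipschitz simple function germs*, Proc. London Math. Soc. 121 (2020), 51–82.

[NT] N. Nguyen, S. Trivedi, *Invariants and classification of simple function germs with respect to Lipschitz $\mathcal A$-equivalence*, J. Singul. 25 (2022).

[PT] L. Păunescu, M. Tibăr, *Concentration of curvature and Lipschitz invariants of holomorphic functions of two variables*, J. London Math. Soc. 100 (2019), 203–222.

[Ru] M. A. S. Ruas, *Old and new results on density of stable mappings*, in: Handbook of Geometry and Topology of Singularities III, Springer, 2022.

[RT] M. A. S. Ruas, S. Trivedi, *Bi-Lipschitz geometry of contact orbits in the boundary of the nice dimensions*, Asian J. Math. 23 (2019).

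[Sa] J. E. Sampaio, *Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones*, Selecta Math. 22 (2016), 553–559.
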